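# Heights of permanental ideals and the singular locus of the permanent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a generic $m\times n$ matrix, $m\le n$, over a field of characteristic different from 2. We prove that its $s\times s$ permanents generate an ideal of height $(m-s+1)n$, except when $s=m=n$. In particular the singular locus of the $n\times n$ permanent has codimension $2n$. This solves a problem going back to von zur Gathen and proves a conjecture of Boralevi, Carlini, Michałek and Ventura. We also find the components of largest dimension. The proof resembles a procedure from the theory of order ideals: pull back along arcs, discard the torsion, and apply Krull's height theorem.

## Introduction

Let $K$ be a field of characteristic different from 2, and let $X$ be an $m\times n$ matrix of indeterminates with $m\le n$. The *permanent* of a square matrix is obtained from the formula for the determinant by making all signs positive. For $1\le s\le m$ we write $P_s(X)\subset K[X]$ for the ideal generated by the permanents of the $s\times s$ submatrices of $X$.

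The corresponding ideal of minors has height $(m-s+1)(n-s+1)$; see Eagon and Northcott [1962]. Much less is known for permanents. When $m=n$, the ideal $P_{n-1}(X)$ defines the singular locus of the hypersurface $\operatorname{per}X=0$. Von zur Gathen [1987] showed that its height is at least 5 for $n\ge3$, and used this to bound the size of determinantal expressions for the permanent. The matrices with two zero rows show that the height is at most $2n$. The gap between these bounds leads to the following question (see also Landsberg [2017, Chapter 6]):

> *What is the height of $P_s(X)$? In particular, what is the codimension of the singular locus of the permanent?*

The cases $s=2$ and $s=3$ were studied by Laubenbacher and Swanson [2000] and by Kirkup [2008]. Alper, Bogart and Velasco [2017] used the value 8 for the singular locus of the $4\times4$ permanent. For large $n$, the best lower bound known to us is 6, due to Boralevi, Carlini, Michałek and Ventura [2025]. They also conjectured that the maximal permanents of a generic $m\times(m+1)$ matrix form a regular sequence, and proved this for $m\le4$.

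We answer the question in all cases. The following restates Theorem 3.1.

**Theorem.** *Unless $s=m=n$,*
$$\operatorname{ht}P_s(X)=(m-s+1)\,n .$$
*In particular, for $n\ge2$ the singular locus of the $n\times n$ permanent has codimension $2n$ in the space of matrices.*

The method has a parallel in the generalized height theorem of Eisenbud, Huneke and Ulrich [2002, 3.1]. They estimate the height of an order ideal by extending scalars to a discrete valuation ring and removing the torsion. Their estimates are upper bounds. We use a similar procedure to obtain lower bounds: the torsion supplies additional equations on the closed fiber.

The smallest example shows how this happens. The maximal permanents of
$$\begin{pmatrix}1&tu_1&tu_2\\ v&a_1&a_2\end{pmatrix}$$
are $f_1=a_1+tu_1v$, $f_2=a_2+tu_2v$ and $g=t(u_1a_2+u_2a_1)$. Setting $t=0$ leaves an ideal of height 2. However,
$$tu_2f_1+tu_1f_2-g=2t^2u_1u_2v .$$
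If we remove the $t$-torsion first, we gain the equation $u_1u_2v$, and the height becomes 3. For minors the corresponding combination is zero. This is where the two theories part, and it is why characteristic 2 must be excluded.

Sections 1 and 2 carry out this computation in general, and Section 3 proves the theorem. In Section 4 we show that, apart from one family of cases, every component of largest dimension has a zero row or column. Section 5 treats the remaining family. The following is Theorem 5.2 together with Corollary 5.3.

**Theorem.** *The maximal permanents of a generic $(n-1)\times n$ matrix form a regular sequence and generate a radical ideal. If $K$ is algebraically closed and $n\ge5$, this ideal has exactly $2n$ minimal primes, and the singular locus of the $n\times n$ permanent has exactly $2n^2+n$ components of codimension $2n$.*

In the last section we deduce that expansion along a row is a shortest way to write the permanent as a sum of products of two factors of positive degree. We also bound the ranks of maximal Cohen–Macaulay modules over the permanental hypersurface, and we compute the codimension of the singular locus of the hafnian.

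## 1. Arcs and Row Ideals

Heights do not change under field extension, and an ideal is radical if its extension is. We therefore assume from now on that $K$ is algebraically closed. A *component* is an irreducible component.

We begin with three standard facts, stated in the form in which they will be used.

**Proposition 1.1.** *Let $Y\subset K^a\times K^b$ be an irreducible closed set containing the origin. Let $\mathcal Y\subset K^a\times K^b\times K$ be the closure of*
$$\{(p,q,t)\mid t\neq0,\ (p,tq)\in Y\}.$$

1. *The set $\mathcal Y$ is irreducible, and a polynomial $f$ vanishes on it whenever some $t^ef$ does.*
2. *The set $\mathcal Y\cap\{t=0\}$ is nonempty, and each of its components has dimension $\dim Y$.*

*Proof.* The displayed set is isomorphic to $Y\times(K\setminus0)$, which gives (1) and $\dim\mathcal Y=\dim Y+1$. The line $p=q=0$ lies in $\mathcal Y$, so $t$ has a zero on $\mathcal Y$. Krull's theorem now gives (2). ∎

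The next lemma resembles the semicontinuity argument of Eisenbud, Huneke and Ulrich [2002, 2.4].

**Lemma 1.2.** *If $Y$ is a closed cone in a vector space and $L$ is a linear subspace of codimension $c$, then $\dim Y\le\dim(Y\cap L)+c$.*

*Proof.* Every component of $Y$ meets $L$ at the origin. Apply Krull's theorem there. ∎

Permanents are linear in each row. Thus the equations involving a given row $z$ generate a row ideal, that is, the ideal of entries of $z\varphi$ for some matrix $\varphi$. The following lemma lets us detect the vanishing of $z$ at the center of an arc.

**Lemma 1.3.** *Let $\varphi$ be a matrix with $n$ rows whose entries are regular functions on an affine algebraic set $T$, and put*
$$S=\{(\tau,z)\in T\times K^n\mid z\varphi(\tau)=0\}.$$

1. *If $z$ vanishes on a component $Z$ of $S$, then $\varphi$ has rank $n$ at a general point of $Z$.*
2. *If $\varphi$ has rank $n$ at one point of an irreducible closed subset of $S$, then $z$ vanishes on that subset.*

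*Proof.* If (1) failed, the solutions of $z\varphi=0$ would form a vector bundle of positive rank over a dense open subset of $Z$. Its closure would be an irreducible subset of $S$ properly containing $Z$. In (2), the rank is $n$ on a dense open subset, and $z=0$ there. ∎

## 2. Bordered Matrices

Let $V_r(m,n)$ be the set of $m\times n$ matrices all of whose $(r+1)\times(r+1)$ permanents vanish. Following a common practice (see for instance Yu [1999]), we compute with permanents in a commutative algebra whose generators have square zero:
$$B=K[x_1,\dots,x_{m-1},y_1,\dots,y_{n-1}]/(x_i^2,\ y_j^2).$$
It is bigraded, and the squarefree monomials $x_Iy_J$ form a basis. We identify a row vector $u\in K^{n-1}$ with $\sum u_jy_j$, and a column vector $v\in K^{m-1}$ with $\sum v_ix_i$. If $A$ is an $(m-1)\times(n-1)$ matrix with rows $l_i$, we set
$$A^{[s]}=\sum_{|I|=|J|=s}\operatorname{per}(A_{IJ})\,x_Iy_J=\sum_{|I|=s}x_I\prod_{i\in I}l_i .$$
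In particular $A^{[0]}=1$.

**Lemma 2.1.** *Let $\beta\in B$ be nonzero and bihomogeneous, of degree $a$ in $x$ and degree $b$ in $y$. Then:*

1. $\dim\{v\mid v\beta=0\}\le a$;
2. $\dim\{u\mid u^2\beta=0\}\le b+1$;
3. $\dim\{(u,v)\mid u^2v\beta=uv^2\beta=0\}\le a+b+\max\{m-1-a,\ n-1-b,\ 2\}$.

*Proof.* Choose a monomial $x_Iy_J$ occurring in $\beta$, with coefficient $c\ne0$. Suppose $\gamma\in B$ involves none of the variables in $x_Iy_J$. For a monomial $\mu$ in the remaining variables, the coefficient of $\mu x_Iy_J$ in $\gamma\beta$ is $c$ times the coefficient of $\mu$ in $\gamma$. Hence $\gamma\beta=0$ implies $\gamma=0$.

Each of the three sets is a cone. Impose the equations $v_i=0$ for $i\in I$ and $u_j=0$ for $j\in J$, as far as these variables are present. By Lemma 1.2 the dimensions drop by at most $a$, $b$ and $a+b$, respectively. By the first paragraph the remaining conditions are, respectively,
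$$v=0,\qquad u^2=0,\qquad u^2v=uv^2=0 .$$
Since 2 is invertible, a linear form in $B$ has square zero exactly when it has at most one nonzero coefficient. This proves (1) and (2).

In the third case $u$ and $v$ involve disjoint sets of variables. Therefore $u=0$, or $v=0$, or $u^2=v^2=0$. These three loci have dimensions at most $m-1-a$, $n-1-b$ and 2. ∎

Fix $r\ge1$. Let $\mathcal W$ be the set of quadruples $(A,u,v,t)$ satisfying
$$A^{[r]}+t\,uvA^{[r-1]}=0,\qquad u^2vA^{[r-1]}=0,\qquad uv^2A^{[r-1]}=0, \tag{$*$}$$
and put $W=\mathcal W\cap\{t=0\}$. By the *rows* of such a quadruple we mean the vectors $(v_i,a_{i1},\dots,a_{i,n-1})$. Its *columns* are the vectors $(u_j,a_{1j},\dots,a_{m-1,j})$. A set of matrices or quadruples *has a zero row* if one and the same row vanishes at all of its points, and similarly for columns.

The next proposition is the main step. Inverting an entry is the classical way to begin an induction on ideals of minors, and torus actions were applied to permanental varieties by Boralevi, Carlini, Michałek and Ventura [2025]. The additional information here is in the last two equations of $(*)$.

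**Proposition 2.2.** *Let $Y$ be a component of $V_r(m,n)$, where $1\le r<m\le n$. After a permutation of rows and columns, there is an irreducible closed set $\mathcal Y\subset\mathcal W$ with the following properties.*

1. *The set $\mathcal Y\cap W$ is nonempty, and all of its components have dimension $\dim Y-1$.*
2. *If $\mathcal Y$ has a zero row, or a zero column, then so does $Y$.*

*Proof.* The torus that scales rows and columns is connected, so it preserves $Y$. Thus $Y$ is a nonzero cone, and by Borel's fixed point theorem its projectivization contains a fixed point. The entries of a matrix have distinct weights, so this point is a matrix with just one nonzero entry. Move that entry to the upper left corner.

The matrices in $Y$ whose corner entry is 1 form an irreducible set of dimension $\dim Y-1$. In the remaining coordinates this set contains the origin. Apply Proposition 1.1, letting $t$ scale the rest of the first row. The resulting set $\mathcal Y$ is the closure of the set of $(A,u,v,t)$ with $t\ne0$ and
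$$\begin{pmatrix}1&tu\\ v&A\end{pmatrix}\in Y .$$
It has properties (1) and (2).

It remains to check $(*)$. Consider the $(r+1)\times(r+1)$ permanents of the displayed matrix. Those using both the first row and the first column are the coefficients of $A^{[r]}+tuvA^{[r-1]}$. Those using only one of the two are the coefficients of $tuA^{[r]}$ and of $vA^{[r]}$. These three expressions therefore vanish on $\mathcal Y$. Multiplying the first by $tu$, and then by $v$, we find
$$t^2u^2vA^{[r-1]}=0,\qquad t\,uv^2A^{[r-1]}=0$$
on $\mathcal Y$. By Proposition 1.1(1) we may cancel the powers of $t$. ∎

## 3. The Height Theorem

**Theorem 3.1.** *If $0\le r\le m\le n$ and $n\ge r+2$, then $\dim V_r(m,n)=rn$.*

*Proof.* The matrices supported in the first $r$ rows give $\dim V_r(m,n)\ge rn$. We prove the opposite inequality by induction on $r$. The cases $r=0$ and $r=m$ are clear, so assume $1\le r<m$. By Proposition 2.2 it suffices to show that $\dim W\le rn-1$.

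On $W$ we have $A^{[r]}=0$. Thus $A$ lies in $V_{r-1}(m-1,n-1)$, which has dimension $(r-1)(n-1)$ by induction.

Suppose $A^{[r-1]}\neq0$. By Lemma 2.1(3), the pairs $(u,v)$ lying over $A$ form a set of dimension at most
$$2(r-1)+\max\{m-r,\ n-r,\ 2\}=n+r-2 .$$
This part of $W$ therefore has dimension at most
$$(r-1)(n-1)+n+r-2=rn-1 .$$

If $A^{[r-1]}=0$, then $r\ge2$ and $A\in V_{r-2}(m-1,n-1)$. By induction this part of $W$ has dimension at most
$$(r-2)(n-1)+(m-1)+(n-1)\le rn-r\le rn-2 .\qquad ∎$$

**Remark 3.2.** The proof also describes the case of equality. Let $Z\subset W$ be irreducible and closed of dimension $rn-1$. Then $Z$ is a component of $W$. The projection to $A$ maps $Z$ dominantly to a component of $V_{r-1}(m-1,n-1)$ of dimension $(r-1)(n-1)$, and the general fiber has dimension $n+r-2$.

**Corollary 3.3.** *Let $X$ be a generic $m\times n$ matrix.*

1. *If $m=n\ge2$, the singular locus of $\operatorname{per}X=0$ has codimension $2n$ in $K^{n\times n}$.*
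2. *If $m<n$, then $\operatorname{ht}P_m(X)=n$. If $n=m+1$, the maximal permanents form a regular sequence.*

*Proof.* The partial derivatives of $\operatorname{per}X$ generate $P_{n-1}(X)$, and this ideal contains $\operatorname{per}X$. Thus (1) is the case $r=n-2$ of Theorem 3.1. For (2) take $r=m-1$, and note that an $(n-1)\times n$ matrix has $n$ maximal permanents. ∎

## 4. Components of Largest Dimension

The same degeneration identifies the components on which the bound of Theorem 3.1 is attained.

**Theorem 4.1.** *Suppose that $0\le r<m\le n$, that $n\ge r+2$, and that $(m,n)\neq(r+1,r+2)$. Let $Y$ be a component of $V_r(m,n)$ of dimension $rn$. Then $Y$ has a zero row, or else $m=n$ and $Y$ has a zero column.*

*Proof.* We use induction on $r$, the case $r=0$ being clear. Take $\mathcal Y$ as in Proposition 2.2, and let $Z$ be a component of $\mathcal Y\cap W$. By Remark 3.2 it is a component of $W$.

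It is enough to prove the assertion for $Z$. Indeed, the coefficient of $x_Iy_J$ in any of the equations $(*)$ is a linear form in the $i$th row if $i\in I$, and does not involve that row otherwise. Hence $W$ and $\mathcal W$ have the form considered in Lemma 1.3. If the $i$th row vanishes on $Z$, part (1) of that lemma, applied to $W$, shows that the coefficient matrix has rank $n$ at a point of $Z\subset\mathcal Y$. By part (2) the row vanishes on $\mathcal Y$, and hence $Y$ has a zero row. The same argument applies to columns.

Suppose then that $Z$ has no zero row and, if $m=n$, no zero column. Let $Z^\circ\subset Z$ be the dense open set where all rows are nonzero and, if $m=n$, all columns are nonzero.

Let $Y'$ be the component of $V_{r-1}(m-1,n-1)$ dominated by $Z$. By induction, transposing if necessary when $m=n$, we may assume that the last row of $A$ vanishes on $Y'$. Fix a general $A\in Y'$ and put $\beta=A^{[r-1]}$. This element does not involve $x_{m-1}$. Applying Lemma 1.3(1) to $Y'$ and its last row gives
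$$u\beta\neq0\quad\text{for every }u\neq0. \tag{4.1}$$

The fiber of $Z^\circ$ over $A$ has dimension $n+r-2$. Its part with $u=0$ has dimension at most $m-1$, which is smaller unless $r=1$ and $m=n$. In that case $A=0$, and this part is empty because the columns are nonzero. So the fiber contains an irreducible locally closed set $\Phi$ of dimension $n+r-2$ on which $u\ne0$.

Write $v=w+v_{m-1}x_{m-1}$. On $\Phi$ we have $v_{m-1}\ne0$, since the last row is nonzero. The terms divisible by $x_{m-1}$ in the last two equations of $(*)$ give
$$u^2\beta=0,\qquad w\,u\beta=0. \tag{4.2}$$
By Lemma 2.1(2), $u$ varies in a set of dimension at most $r$. For fixed $u$, (4.1) and Lemma 2.1(1) show that $w$ varies in a space of dimension at most $r-1$. Counting $v_{m-1}$ as well, we obtain $n+r-2\le2r$. It follows that $n=r+2$, and hence $m=n$. Moreover $u$ sweeps out a dense subset of an irreducible hypersurface $H\subset K^{r+1}$.

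Let $l_1,\dots,l_r$ be the first $r$ rows of $A$. If some $l_s$ were zero, then
$$\beta=\prod_{i\le r,\ i\ne s}x_il_i ,$$
and (4.1) and (4.2) would force $v_s=0$. This would be a zero row, so all the $l_s$ are nonzero.

Define symmetric bilinear forms $b_1,\dots,b_r$ on $K^{r+1}$ by
$$b_s(z,z')\,y_1\cdots y_{r+1}=zz'\prod_{i\le r,\ i\neq s}l_i .$$
They have the following properties:

- The vector $l_s$ lies in the kernel of $b_s$, because $A^{[r]}=0$.
- The kernels of the $b_s$ have zero intersection, by (4.1).
- The quadratic forms $q_s(z)=b_s(z,z)$ contain no squares of variables, and they vanish on $H$ by (4.2).

By the first two properties, the $b_s$ are not all multiples of a single form. Therefore $H$ is a hyperplane $\lambda=0$, and $q_s=\lambda\mu_s$ for linear forms $\mu_s$. A common zero of $\lambda,\mu_1,\dots,\mu_r$ lies in all the kernels, so these $r+1$ linear forms are independent.

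Since $q_s$ contains no squares, no $\mu_s$ involves a variable occurring in $\lambda$. As the $\mu_s$ span a space of dimension $r$, the form $\lambda$ involves just one variable, say the $j$th. The kernel of $b_s$ is given by $\lambda=\mu_s=0$, so the $j$th entry of every $l_s$ is zero. Also $u_j=0$ on $\Phi$. Thus the $j$th column vanishes on $\Phi$, contrary to the definition of $Z^\circ$. ∎

**Corollary 4.2.** *If $1\le r<m\le n$ and $n\ge r+3$, the components of $V_r(m,n)$ of dimension $rn$ are the spaces of matrices supported in $r$ given rows and, when $m=n$, their transposes.*

*Proof.* Transposing if necessary, we may delete a zero row to obtain a component of $V_r(m-1,n)$ of the same dimension. Repeat until $r$ rows are left. ∎

## 5. Maximal Permanents

We turn to the case excluded from Theorem 4.1. For $n\ge2$ put
$$C=V_{n-2}(n-1,n),\qquad \Sigma=V_{n-2}(n,n),\qquad d=n(n-2).$$
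Both sets have dimension $d$, and $C$ is equidimensional by Corollary 3.3(2). Let $p_j$ be the maximal permanent that omits the $j$th column. We call a point of $C$ *singular* if $dp_1,\dots,dp_n$ are linearly dependent there.

**Lemma 5.1.** *The singular points of $C$ form a set of dimension at most $d-1$. Those having no zero row and no zero column form a set of dimension at most $d-2$.*

*Proof.* Adjoin a row $z$ to a matrix $L\in C$. The permanent of the resulting square matrix is $\sum z_jp_j(L)$. Hence the square matrix lies in $\Sigma$ exactly when $\sum z_j\,dp_j=0$ at $L$. Each singular point of $C$ thus extends to a family of points of $\Sigma$ with $z\neq0$, of dimension at least 1. This proves the first assertion.

If $L$ has no zero row or column, the same is true of these square matrices. By Theorem 4.1 they lie on components of $\Sigma$ of dimension less than $d$. ∎

For $n\ge3$ there are $2n-1$ evident components of $C$. We may set a row equal to zero, or we may set a column equal to zero and require the complementary permanent, an irreducible polynomial, to vanish. Any component with a zero row or column is one of these. For $n=4$, Kirkup [2008] found one further component.

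**Theorem 5.2.** *The elements $p_1,\dots,p_n$ form a regular sequence and generate a radical ideal. For $n\ge5$, the set $C$ has exactly one component besides the evident ones.*

*Proof.* The ideal is a complete intersection by Corollary 3.3, and it is generically reduced by Lemma 5.1. Hence it is radical. Assume now that $n\ge5$.

Let $T$ be the space of $(n-2)\times n$ matrices, so that $\dim T=d$. For $\tau\in T$ let $\varphi(\tau)$ be the symmetric $n\times n$ matrix with zero diagonal whose $(a,b)$ entry is the permanent of $\tau$ with columns $a$ and $b$ omitted. Then
$$C=\{(\tau,z)\mid z\varphi(\tau)=0\}.$$
Let $T_j$ be the locus where $\varphi$ has corank $j$. Over $T_j$ the set $C$ is a vector bundle of rank $j$. Consequently $T_j$ has codimension at least $j$, and the components of $C$ correspond bijectively to those components of the sets $T_j$ that have codimension exactly $j$. In particular $\det\varphi\neq0$. The evident components have $j=0$ or $j\ge n-2$.

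*Step 1: every other component has $j=1$.* Let $Y$ be a component with no zero row or column, lying over a component $Z$ of $T_j$. Then $j\neq0$, and $Z$ has no zero row.

Suppose the $a$th column vanishes on $Z$. Then $\varphi$ is supported in its $a$th row and column, and $z_a\varphi_{ab}=0$ on $Y$ for all $b$. Since $z_a$ does not vanish identically on $Y$, we get $\varphi=0$ on $Z$. Thus $j=n$, and $Z$ is dense in a component of $V_{n-3}(n-2,n)$ of dimension $n(n-3)$. By Theorem 4.1 it has a zero row, a contradiction. So $Z$ has no zero column either.

Now suppose $j\ge2$. Let $\tau$ be a general point of $Z$ and put $U=\ker\varphi(\tau)$. For $z,z'\in U$ and $\xi\in T$, consider $z\,d\varphi(\xi)\,z'^{\,t}$. This vanishes if $\xi$ is tangent to $Z$, as one sees by extending $z,z'$ to local sections of the kernel bundle on $Z$ and differentiating. Thus each $z\in U$ gives a pairing between $U$ and the normal space to $Z$. Both spaces have dimension $j$, and the pairing depends linearly on $z$.

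The determinant of the pairing vanishes on a cone in $U$ of dimension at least $j-1\ge1$. For $z$ in this cone there is a nonzero $z'\in U$ with $z\,d\varphi\,z'^{\,t}=0$. Since also $\varphi z'^{\,t}=0$, we have $\sum z'_a\,dp_a=0$ at $(\tau,z)$. Letting $\tau$ and $z\ne0$ vary, we obtain singular points with no zero row or column, forming a set of dimension at least $(d-j)+(j-1)=d-1$. This contradicts Lemma 5.1.

*Step 2: the form $D=\det\varphi$ is irreducible.* By Step 1 and the assumption $n\ge5$, no component of $C$ has $j=2$. Hence the locus of corank at least 2 has codimension at least 3 in $T$.

Let $\tau\in T_1$, and let $z$ span the kernel of $\varphi(\tau)$. Then $\tau$ has no zero row or column, since otherwise $\varphi(\tau)$ would have rank at most 2. The differential of $D$ at $\tau$ is a nonzero multiple of $z\,d\varphi\,z^t$. If it vanishes, then $(\tau,cz)$ is a singular point of $C$ for every $c\ne0$. By Lemma 5.1 such $\tau$ form a set of dimension at most $d-3$.

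It follows that the locus $D=dD=0$ has codimension at least 3. A factorization $D=D_1D_2$ into forms of positive degree would place the cone $D_1=D_2=0$ inside this locus, contrary to Krull's theorem. Thus $D$ is irreducible, $T_1$ is dense in its zero set, and exactly one component of $C$ has $j=1$. ∎

By Bézout's theorem, the additional component has degree $(n-1)^n-n^2+1$.

**Corollary 5.3.** *For $n\ge5$, the singular locus of the $n\times n$ permanent has exactly $2n^2+n$ components of codimension $2n$.*

*Proof.* By Theorem 4.1, these are the sets obtained by inserting a zero row into a component of $C$, together with their transposes. There are $2\binom n2$ with two zero rows or two zero columns, $n^2$ with a zero row and a zero column, and $2n$ arising from the additional component of Theorem 5.2. ∎

## 6. Strength, Low Rank Modules and Hafnians

We first combine Corollary 3.3 with upper bounds for heights. The argument for the next corollary is the usual comparison of strength with the singular locus; see Ananyan and Hochster [2020].

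**Corollary 6.1.** *Let $X$ be a generic $n\times n$ matrix, $n\ge2$. If $\operatorname{per}X=f_1g_1+\dots+f_sg_s$, where the $f_i$ and $g_i$ have no constant terms, then $s\ge n$.*

*Proof.* All partial derivatives of $\operatorname{per}X$ lie in the proper ideal generated by the $f_i$ and $g_i$. Krull's theorem gives $2n\le2s$. ∎

Expansion along a row attains this bound.

The generalized principal ideal theorem for order ideals has the following consequence (Bruns [1981, Corollary 1]). If $\psi$ is an $N\times N$ matrix over a Noetherian local ring, $I_{e+1}(\psi)=0$, and $I_e(\psi)$ is proper, then $\operatorname{ht}I_e(\psi)\le2(N-e)+1$. Its use for modules over hypersurfaces is also due to Bruns.

**Corollary 6.2.** *Let $R$ be the local ring at the origin of the hypersurface defined by the $n\times n$ permanent, $n\ge2$. Every nonfree maximal Cohen–Macaulay $R$-module has rank at least $n-1$.*

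*Proof.* Such a module has a square minimal presentation matrix $\psi$ over the ambient regular local ring. If $N$ is its size and $s$ is the rank of the module, then $N>s$. Over $R$ we have $I_{N-s+1}(\psi)=0$, and $I_{N-s}(\psi)$ defines the nonfree locus. This locus lies in the singular locus by the Auslander–Buchsbaum formula. Hence
$$2n-1\le\operatorname{ht}I_{N-s}(\psi)\le2s+1 .\qquad ∎$$

By contrast, the cokernel of $X$ is a nonfree maximal Cohen–Macaulay module of rank one over the hypersurface $\det X=0$.

Finally, the method applies to hafnians. The *hafnian* of a symmetric matrix of even size with zero diagonal is the sum, over all perfect matchings of its index set, of the products of the corresponding entries.

**Proposition 6.3.** *Assume that $\operatorname{char}K\neq2,3$, and let $N\ge4$ be even. The singular locus of the $N\times N$ hafnian has codimension $2N-2$ in the space of symmetric matrices with zero diagonal.*

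*Proof.* Expansion along a row and Krull's theorem show that the codimension is at most $2N-2$.

Let $H_r(N)$ be the locus where all principal hafnians of size $2r+2$ vanish. We show by induction on $r$ that
$$\dim H_r(N)\le r(N-1)\quad\text{for }N\ge2r+4 .$$
For $N=2r+4$ this is the remaining inequality. The case $r=0$ is clear.

For $r\ge1$ we argue as in Proposition 2.2. The torus scales $a_{ij}$ by $t_it_j$, and these weights are distinct. Thus, after renumbering, a given component contains the matrix with $a_{12}=a_{21}=1$ and all other entries zero. Write $u,v$ for the remaining parts of the first two rows, and $A$ for the complementary matrix. Regard $u$ and $v$ as linear forms in the same $N-2$ variables $x_i$ of square zero, and set $A^{[s]}=\sum_{|I|=2s}\operatorname{haf}(A_I)x_I$.

After replacing $u$ by $tu$, the hafnians involving at least one of the first two indices are the coefficients of $A^{[r]}+tuvA^{[r-1]}$, $tuA^{[r]}$ and $vA^{[r]}$. We therefore obtain $(*)$ again, and it suffices to prove $\dim W\le r(N-1)-1$.

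We claim that, in $e\ge4$ variables, the equations $u^2v=uv^2=0$ define a set of dimension at most $e$. This is clear where $u$ and $v$ each have at most one nonzero entry. By symmetry, suppose that $u$ has at least two. Then $u^2v=0$ forces $v$ to vanish outside the support of $u$. On that support put $c_i=v_i/u_i$. For distinct indices $i,j,k$ the equations become
$$c_i+c_j+c_k=0,\qquad c_ic_j+c_ic_k+c_jc_k=0 .$$
Supports of size 2 or 3 give dimension 4. Larger supports force $v=0$, because 3 is invertible. This proves the claim.

If $A^{[r-1]}\ne0$, choose a monomial $x_I$ occurring in it and impose the $4(r-1)$ equations $u_i=v_i=0$ for $i\in I$. As in Lemma 2.1, the claim with $e=N-2r$ bounds the dimension of the fiber over $A$ by $4(r-1)+N-2r$. This part of $W$ has dimension at most
$$(r-1)(N-3)+N+2r-4=r(N-1)-1 .$$
If $A^{[r-1]}=0$, then $r\ge2$, and this part of $W$ has dimension at most
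$$(r-2)(N-3)+2(N-2)\le r(N-1)-1 .\qquad ∎$$
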